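\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\sT}{\mathsf T}
\newcommand{\sz}{\mathsf z}
\newcommand{\sa}{\mathsf a}
\newcommand{\sX}{\mathsf X}
\newcommand{\sL}{\mathsf L}
\newcommand{\sD}{\mathsf D}
\newcommand{\g}{\mathfrak g}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
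\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}

\title[Quantum K-theory and Lagrangian intersections]{Quantum K-theory of Quiver Varieties and Lagrangian Intersections in Many-Body Phase Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the quantum equivariant K-theory of an arbitrary Nakajima quiver variety is the algebra of functions on the scheme-theoretic intersection of two explicit Lagrangian subvarieties in the phase space of a trigonometric Ruijsenaars-Schneider model. For unitary nonresonant parameters we prove that the intersection is transversal. For these parameters the Bethe ansatz is therefore complete and the Baxter operators have simple spectrum, for every quiver.
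\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and Earlier Results}
Koroteev, Pushkar, Smirnov and Zeitlin \cite{KPSZ} used quasimaps to attach a quantum K-theory ring $QK_\sT(X)$ to every Nakajima variety $X$. For cotangent bundles of partial flag varieties they proved that quantum tautological classes have symmetric functions of Bethe roots as eigenvalues. For complete flags they identified the ring with the functions on a Lagrangian subvariety in the phase space of the trigonometric Ruijsenaars-Schneider (tRS) model. Their analysis of the spectrum assumes that the torus fixed points are isolated and separated by line bundles.

The many-body description was extended to partial flags in \cite{KSZ} and to quivers of type $A$ in \cite{KZ}, for localized K-theory and nondegenerate Bethe roots. The Bethe equations of a general quiver were derived from quasimap counts in \cite{AO}. Zhou \cite{Zh} described the resulting algebra by abelianization when the fixed points are isolated.

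The Bethe equations alone do not determine the ring. Once denominators are cleared they acquire singular solutions, and only some of these are eigenvalues. This happens already for the Heisenberg chain \cite{NW}. For Gaudin and XXX models of type $A$, Mukhin, Tarasov and Varchenko resolved the difficulty by means of Wronskians, and obtained simplicity of the spectrum from a positive Hermitian form \cite{MTV1,MTV2}. In this paper the tRS phase space takes the place of Wronskians, and does so for all quivers.

\subsection{Main Results and the Structure of the Paper}
Let $X$ be the Nakajima variety of any quiver, possibly with loops and multiple arrows, with dimension vectors $\bv,\bw$ and generic stability. We make no assumption on its fixed points. Let $\cM$ be the phase space of the tRS model with $\bv_i$ particles at each vertex $i$.

Two Lagrangian subvarieties of $\cM$ are defined in Subsection \ref{sub:phase}. The first, $\cN_z$, lies in a level set of the tRS Hamiltonians, with energies prescribed by the K\"ahler parameters $z$. The second, $\cL$, is the closure of the graph of an explicit rational map from positions to momenta, and it records the arrows and the framing.

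We assume throughout that $\hbar$ is not a root of unity, and that the $z_i$ are nonzero and avoid finitely many explicit \emph{resonance} divisors (Definition \ref{def:par}). The remaining equivariant parameters are arbitrary. Our first result is the following (see Theorem \ref{th:main} for the precise form).

\medskip
\noindent{\bf Theorem 1a.} {\it The quantum K-theory ring of any Nakajima variety is the algebra of functions on the scheme-theoretic intersection $\cL\cap\cN_z$ in the tRS phase space.}
\medskip

This extends the many-body description in \cite[Theorem 2a]{KPSZ} from complete flags to all quivers. Our particle positions are the Bethe roots, and the Lagrangian of \cite{KPSZ} is a projection of the family of intersections. The theorem also decides which singular solutions are eigenvalues (Corollary \ref{cor:eig}).

\medskip
\noindent{\bf Theorem 1b.} {\it The joint eigenvalues of the Baxter operators are exactly the points of $\cL\cap\cN_z$, counted with intersection multiplicities. They are the limits of nonsingular configurations along which the Bethe equations hold asymptotically.}
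\medskip

Next we consider \emph{unitary} parameters: $\hbar>1$ is real, and all other parameters have modulus one in the symmetric normalization. They need not be generic, and the framing parameters may coincide. See Theorem \ref{th:trans} for the following two statements.

\medskip
\noindent{\bf Theorem 2a.} {\it For unitary nonresonant parameters the two Lagrangians meet transversally in $\dim H^*(X)$ distinct points. Thus the quantum K-theory ring is semisimple and the Baxter operators have simple joint spectrum. The roots of every eigenvalue are symmetric with respect to the unit circle.}

\medskip
\noindent{\bf Theorem 2b.} {\it For a quiver of finite or affine type and a dominant weight $\bw-C\bv$, Theorem 2a holds for all unitary parameters without exception.}
\medskip

The last statement covers the dominant weight spaces of the periodic homogeneous $\mathfrak{sl}(n)$ XXZ chain in the massive regime. It also covers Hilbert schemes of points in the plane and instanton moduli spaces.

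Section \ref{sec:QK} fixes notation and lists the known facts we use. Section \ref{sec:sh} introduces a module of rational functions in the Bethe roots, together with finitely generated submodules called windows. In Section \ref{sec:str} we write the Euler pairing on $K_\sT(X)$ as a sum of positive integrals over Bethe strings. In Section \ref{sec:ring} we identify $QK_\sT(X)$ with a quotient of the module, and show that the pairing of windows has no quantum corrections. In Section \ref{sec:tRS} we replace the K\"ahler parameters by polynomials. This moves $\cN_z$ through an open part of the phase space and leads to the main theorems.

\subsection{Connections to physics literature and other work}
Gaiotto and Koroteev \cite{GK} proposed that the vacua of linear quiver gauge theories are intersections of Lagrangians in the tRS phase space. Theorem 1a proves a statement of this kind for all quivers. The chart of $\cM$ in which we compute is the group version of the universal centralizer, so the theorem also fits Teleman's picture of gauge theory \cite{Te}.

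Several of our tools are adapted from earlier work. The shuffle algebra, its divisibility conditions along strings and its generation in degree one are studied in \cite{Ne,JN}. The reduction to a zonotope follows \cite{SVdB,HLS}. The use of windows to rule out quantum corrections comes from \cite{AO}. The contour shift in Section \ref{sec:str} is modeled on the Plancherel formulas of \cite{HO,BC}. The passage from positivity to transversality is the strategy of \cite{MTV1}.

\section{Quantum K-theory}\label{sec:QK}

\subsection{Classical Equivariant K-theory}
Fix a quiver with vertex set $I$ and Cartan matrix $C_{ij}=2\delta_{ij}-\#\{i\to j\}-\#\{j\to i\}$. Let $\dim V_i=\bv_i>0$ and $\dim W_i=\bw_i$. Put $G=\prod GL(V_i)$, $\g=\operatorname{Lie}G$ and
\[
\Rep=\bigoplus_{e:i\to j}t_e\Hom(V_i,V_j)\oplus\bigoplus_i\Hom(W_i,V_i),\qquad M=\Rep\oplus\,\hbar\Rep^*.
\]
The torus $\sT$ has coordinates $\hbar^{1/2}$, $t_e$ and the weights $\sa_{i,m}$ of $W_i$.

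Let $\theta\in\ZZ^I$ satisfy $\theta\cdot k\ne0$ for all $0<k\le\bv$. Here vectors are compared componentwise, and $|k|=\sum k_i$. The Nakajima variety is the zero locus of the moment map,
\[
\iota:X\hookrightarrow\widetilde X=M^{\theta\text{-}ss}/G .
\]
We assume that it is nonempty. For $\theta=(1,\dots,1)$ stability means that $V$ is generated by the image of $W$, and we write $X_+$ for $X$.

All K-groups are taken with coefficients in
\[
R=\CC[\sT]\big[(1-\hbar^n)^{-1}:n\ge1\big].
\]
Let $s=(s_a)$ be the Chern roots of all the $V_i$. The roots of $V_i$ have \emph{color} $i$, and the \emph{size} of a set of variables is the vector that counts them by color. Let $\Lambda_k$ be the ring of color-symmetric Laurent polynomials over $R$ in a set of size $k$. Put $\Lambda=\Lambda_\bv$, and let $\fS$ be the Weyl group of $G$. We use two standard facts.

\begin{itemize}
\item[(K1)] The map $\Lambda\to K_\sT(X)$ is onto. This is Kirwan surjectivity \cite{MN}, in the form used in \cite[Section 2.1]{KPSZ}.
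\item[(K2)] The $R$-module $K_\sT(X)$ is free of rank $N=\dim H^*(X)$, and $N$ does not depend on $\theta$. The class of the diagonal in $X\times X$ is $\sum\alpha_j\boxtimes\alpha'_j$ with $\alpha_j,\alpha_j'\in\Lambda$. See \cite{N1}, \cite[Section 7]{N2} and \cite{MN}.
\end{itemize}

The Euler characteristic $\chi(X,\gamma)$ is a rational function on $\sT$, being the character of a finite complex of finitely generated $\CC[M]^G$-modules. By (K2),
\begin{equation}\label{diag}
\gamma=\sum_j\alpha_j\,\chi(X,\alpha'_j\gamma),\qquad \gamma\in K_\sT(X).
\end{equation}
Since $\chi(X,\alpha'_j\gamma)=\chi(\widetilde X,\alpha'_j\iota_*\gamma)$, the map $\iota_*$ is injective.

For a representation $U$ put $e(U)=\prod(1-\xi^{-1})$, the product over its weights. With products over ordered pairs $a\ne b$ of the same color, let
\[
\Delta=\prod(1-s_a/s_b),\qquad\Delta_\hbar=\prod(1-\hbar s_a/s_b).
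\]
Then $e(\hbar\g)=\kappa\Delta_\hbar$, where $\kappa$ is a unit of $R$ that is positive for $\hbar>1$. For $\tau\in\Lambda$ we have $\iota_*(\tau|_X)=\kappa\Delta_\hbar\tau|_{\widetilde X}$.

A cocharacter $d=(d_a)$ grades $M$ and $\g$, and defines a parabolic subgroup $G_{\ge0}$. If a Laurent polynomial $g$ is invariant under the stabilizer $\fS_d$, its direct image under $G\times_{G_{\ge0}}M_{\ge0}\to M$ is
\begin{equation}\label{push}
\sum_{\sigma\in\fS/\fS_d}\sigma\Big(g\,\frac{e(M_{<0})}{e(\g_{<0})}\Big).
\end{equation}
This class vanishes on $\widetilde X$ unless $M_{\ge0}$ contains a stable point, in which case we call $d$ \emph{effective}. Let $\bar d\in\ZZ^I$ be the sum of the $d_a$ by color. Applying stability to each step of the filtration defined by an effective $d$ gives $\theta\cdot\bar d\ge\max|d_a|$.

\subsection{Vertex Functions and the Quantum K-theory Ring}
For a module $A$, let $A((z))$ consist of the series $\sum_{D\in\ZZ^I}c_Dz^D$ with $c_D\in A$ and finitely many terms below any bound on $\theta\cdot D$. We regard $QK_\sT(X)$ as a free $R((z))$-module of rank $N$.

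We refer to \cite{KPSZ,Ok} for the quantum tautological class $\hat\tau$, the bare vertex $V^{(\tau)}$ and the capped vertex $\hat V^{(\tau)}$ of $\tau\in\Lambda$. The vertices depend on the weight $q$ of the torus that rotates $\mathbb P^1$. We use the sheaf $\widehat{\mathcal O}_{\rm vir}=\mathcal O_{\rm vir}\otimes\mathscr K_{\rm vir}^{1/2}$, normalized to be $1$ in degree zero. The additional power of $q$ in \cite{KPSZ} only rescales $z$, and disappears at $q=1$. The following facts hold for every Nakajima variety \cite[Sections 6--8]{Ok}.

\begin{itemize}
\item[(Q1)] The map $\tau\mapsto\hat\tau$ is a ring homomorphism, by the degeneration formula. Since $\hat\tau=\tau|_X+O(z)$, its image spans $QK_\sT(X)$.
\item[(Q2)] We have $\hat V^{(\tau)}=\Psi V^{(\tau)}$, where $\Psi$ is the capping operator. The coefficients of $\hat V^{(\tau)}$ are Laurent polynomials in $q^{1/2}$, and $\hat V^{(\tau)}|_{q=1}=\hat\tau$.
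\item[(Q3)] Localization on the space $\mathsf{QM}^D$ of all quasimaps from $\mathbb P^1$ gives
\[
\chi\big(X,V^{(\tau)}(q)\,V^{(\tau')}(q^{-1})\big)=\sum_Dz^D\chi\big(\mathsf{QM}^D,\widehat{\mathcal O}_{\rm vir}\otimes\tau|_0\otimes\tau'|_\infty\big).
\]
The coefficients are Laurent polynomials in $q^{1/2}$, because $\mathsf{QM}^D$ is proper over the affine quotient. At $q=1$ the series depends only on $\tau\tau'$, and we denote it by $\ell(\tau\tau')$.
\end{itemize}

\subsection{Bethe Equations}
For $x$ of color $i$ and $y$ of color $j$ put
\begin{gather*}
\zeta^+(x|y)=\prod_{e:j\to i}\Big(1-\frac y{t_ex}\Big)\prod_{e:i\to j}\Big(1-\frac{\hbar x}{t_ey}\Big),\\
\zeta(x|y)=\frac{\zeta^+(x|y)}{[(1-y/x)(1-\hbar x/y)]^{\delta_{ij}}},\qquad P(x)=\prod_m\Big(1-\frac{\sa_{i,m}}x\Big).
\end{gather*}
For sets of variables these symbols denote products. Both $\zeta$ and $\zeta^+$ satisfy
\begin{equation}\label{sym}
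\zeta(y|x)=\zeta(x/\hbar\,|y)=\zeta(x|\hbar y).
\end{equation}
For a subset $S$ of the variables let
\[
A_S=P(s_S)\,\zeta(s_S|s_{S^c}),\qquad B_S=P(s_S/\hbar)\,\zeta(s_{S^c}|s_S).
\]
Note that $A_S/B_S=\prod_{a\in S}A_a/B_a$. Define shifted K\"ahler parameters by
\[
\sz_i=z_i(-\hbar^{-1/2})^{\nu_i},\qquad\nu_i=\bw_i+\sum_{j\to i}\bv_j-\sum_{i\to j}\bv_j .
\]
The Bethe equations of \cite{KPSZ,AO} read $A_a/B_a=\sz_i$ for $s_a$ of color $i$. We call $s$ \emph{nonsingular} if no factor in the numerator or denominator of any $A_a$ or $B_a$ vanishes.

For $S$ of size $k$, write $\deg_S$ and $\ord_S$ for the degree at $\lambda=\infty$ and the order at $\lambda=0$ after the substitution $s_S\mapsto\lambda s_S$. Put
\[
c(k)=k\cdot\big(\bw-C(\bv-k)\big).
\]
Counting factors shows that $\sz^kB_S/A_S$ tends to $z^k(-\hbar^{1/2})^{-c(k)}$ as $\lambda\to\infty$, and to $z^k(-\hbar^{1/2})^{c(k)}$ as $\lambda\to0$.

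\begin{definition}\label{def:par}
Let $t\in\sT$, with $\hbar$ not a root of unity, and let $z\in(\CC^\times)^I$.
\begin{enumerate}
\item The pair $(t,z)$ is nonresonant if $z^k\ne(-\hbar^{1/2})^{\pm c(k)}$ for all $0<k\le\bv$. We write $\Bbbk$ for the corresponding localization of $R[z^{\pm1}]$. It is a subring of $R((z))$.
\item The point $t$ is tame if $1<|t_e|<|\hbar|$ for all arrows, and $|\sa/\sa'|<|\hbar|$ for all framing weights $\sa,\sa'$.
\item The point $t$ is unitary if $\hbar^{1/2}>1$, $|t_e|=\hbar^{1/2}$ and $|\sa_{i,m}|=\hbar^{-1/2}$. The pair $(t,z)$ is unitary if in addition all $|z_i|=1$.
\end{enumerate}
\end{definition}

Unitary points are tame, and they are Zariski dense in $\sT$.

\section{The Shuffle Module}\label{sec:sh}

\subsection{Words}
Fix sizes $k_1,\dots,k_m\ge0$ with sum $\bv$, a marked index $o$, and $f\in\Lambda_{k_1}\otimes\dots\otimes\Lambda_{k_m}$. The corresponding \emph{word} is
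\begin{equation}\label{word}
\sum f(s_{S_1},\dots,s_{S_m})\prod_{j<l}\zeta(s_{S_j}|s_{S_l})\prod_{j<o}P(s_{S_j})\prod_{j>o}P(s_{S_j}/\hbar),
\end{equation}
where the sum is over all decompositions of the variables into blocks $S_j$ of size $k_j$. Let $\cF=\cF_\bv$ be the span of all words. Let $\cH_\bv$ be defined in the same way without the factors $P$.

Concatenation makes $\bigoplus_k\cH_k$ an algebra and $\bigoplus_k\cF_k$ a bimodule over it. For $F\in\cH_k$ and $\phi\in\cF_{\bv-k}$, with sums over $S$ of size $k$,
\[
F*\phi=\sum_SF(s_S)\phi(s_{S^c})A_S,\qquad\phi*F=\sum_SF(s_S)\phi(s_{S^c})B_S .
\]
Let $\cF^n\subset\cF$ be the span of the words with at most $n$ variables outside the marked block. It is a $\Lambda$-submodule, and $\cF^0=\Lambda$.

\begin{lemma}\label{lem:words}
\begin{enumerate}
\item $\cF\subset\Delta_\hbar^{-1}\Lambda$.
\item For $\phi\in\cF$ and $S$ of size $k$, the coefficients of the expansions of $\phi(\lambda s_S,s_{S^c})$ at $\lambda=0$ and $\lambda=\infty$ lie in $\cH_k\otimes\cF_{\bv-k}$.
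\item The $\Lambda$-module $\cF^n/\cF^{n-1}$ is generated by the elements $F*1$ with $F\in\cH_k$, $|k|=n$. In it, $1*F=\hbar^{\deg F}F*1$ for homogeneous $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $\Delta_\hbar\phi$ is symmetric and has at most simple poles along $s_a=s_b$, so it has none.

(2) Intersect each block with $S$ and with $S^c$. The factors $\zeta$ between $S$ and $S^c$ expand into series whose coefficients are Laurent polynomials. Absorb these coefficients, and the factors $P$ that involve $s_S$, into $f$.

(3) The map $\Lambda_k\otimes\Lambda\to\Lambda_k\otimes\Lambda_{\bv-k}$ is onto. Hence words with two blocks have the form
\[
H_k^+(f)=\sum_Sf(s_S;s)A_S,\qquad H_k^-(f)=\sum_Sf(s_S;s)B_S,\qquad f\in\Lambda_k\otimes\Lambda .
\]
Let $\phi$ be a sum of such words and let $2l\le\bv$. Write $s=(x,x',y)$ with $x=s_S$ and $x'$ of size $l$, and let $\rho_l\phi$ be the value of $\phi/A_S$ at $x'=\hbar x$. Only the terms with $x$ in the first block and $x'$ in the second have enough poles to contribute. By \eqref{sym},
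\[
\rho_lH_k^+(f)=H^+_{k-l}\big(f(x,\,\cdot\,;x,\hbar x,y)\big),\qquad
\rho_lH_k^-(f)=H^-_{k-l}\big(f(\hbar x,\,\cdot\,;x,\hbar x,y)\big).
\]
The right-hand sides are words in $y$, and vanish unless $l\le k$. In particular $\rho_{l'}\rho_l=\rho_{l+l'}$.

Take $l$ maximal with $\rho_l\phi\ne0$. By (1), $\rho_l\phi$ has no poles, so it equals $\rho_lH_l^+(g)$ for some $g$. Subtracting $H^+_l(g)$ changes $\rho_{l'}\phi$ only for $l'\le l$. Since $\rho_0\phi=\phi$, repeating this step writes $\phi$ as a sum of words $H_l^+$. For $\phi=H_k^-(f)-H_k^+(f(\hbar x;s))$ we have $\rho_l\phi=0$ unless $l<k$. Thus
\[
H_k^-(f)=H_k^+\big(f(\hbar x;s)\big)+\sum_{l<k}H_l^+(g_l).
\]
In a longer word, apply this identity to the marked block and its right neighbor. The other blocks interact symmetrically with the union of these two. Moving all blocks to the left of the marked one proves (3).
\end{proof}

Let $\cC_0\subset\cF$ be the span of all $F*\phi$ with $F\in\cH_k$, $k>0$. By Lemma \ref{lem:words}(3), $\cF=\Lambda+\cC_0$. The polynomial $\Delta_\hbar\,(F*\phi)$ has the form \eqref{push} with $d=-1_S$, where $1_S$ is the indicator vector of $S$. So it vanishes on $\widetilde X_+$. As $\iota_*$ is injective, restriction to $X_+$ extends to a surjection
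\begin{equation}\label{restr}
\cF\to K_\sT(X_+)
\end{equation}
that kills $\cC_0$.

\subsection{Twisted Commutators}
Given polynomials $p_i(u)$, write $p(s_a)=p_i(s_a)$ for $s_a$ of color $i$, and extend this multiplicatively to sets. Over any $R$-algebra containing $q^{\pm1/2}$ and the coefficients of $p$, let $\cC_{p,q}$ be the span of the elements
\begin{equation}\label{comm}
F*\phi-q^{\nu\cdot k/2}\,\phi*\big(p(x)F(x/q)\big),\qquad F\in\cH_k,\quad\phi\in\cF_{\bv-k},\quad k>0 .
\end{equation}
For $q=1$ it is a $\Lambda$-submodule. Taking for $p_i$ the constants $\sz_i$, put
\[
\cB=(\cF\otimes\Bbbk)/\cC_{\sz,1}.
\]

\begin{lemma}\label{lem:cyc}
The map $\Lambda\otimes\Bbbk\to\cB$ is onto. Thus $\cB$ is a commutative $\Bbbk$-algebra.
\end{lemma}

\begin{proof}
Let $F\in\cH_k$ be homogeneous of degree $m$, with $|k|=n>0$, and work modulo $\cF^{n-1}$ and $\cC_{\sz,1}$. By Lemma \ref{lem:words}(3), $F*1$ is killed by $1-\hbar^m\sz^k$.

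Write $\det x$ for the product of the variables in a set $x$. Each $\det s_S$ is a root of $\prod_S(u-\det s_S)\in\Lambda[u]$, whose constant term is a unit. So $F*1$ is a $\Lambda$-combination of the elements $(F\det^j)*1$ with $j\ge1$. It is therefore also killed by a product of factors $1-\hbar^{m+jn}\sz^k$ with $j\ge1$. Since $1-\hbar^{jn}$ is invertible, the two annihilators generate the unit ideal. Hence $F*1=0$, and we conclude by induction on $n$.
\end{proof}

\subsection{Windows}
Form a graph whose vertices are the variables and one more vertex $\infty$. Two distinct variables of colors $i,j$ are joined by $3\delta_{ij}-C_{ij}$ edges. A variable of color $i$ is joined to $\infty$ by $\bw_i$ edges. To an edge $h$ oriented from $a$ to $b$ attach the vector $u_h=1_a-1_b$, where $1_\infty=0$.

Let $b(S)$ be the number of edges leaving $S$. It is positive for $S\ne\emptyset$: otherwise $1_S$ would be a central cocharacter acting trivially on $M$, and $X$ would be empty. By the max-flow min-cut theorem,
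\[
Z:=\sum_h\big[-\tfrac12,\tfrac12\big]u_h=\big\{\chi:\ |\chi(S)|\le b(S)/2\ \text{for all }S\big\},\qquad\chi(S)=\sum_{a\in S}\chi_a .
\]
Put $\sD=\Delta_\hbar\prod_{a<b}\big((s_a/s_b)^{1/2}-(s_b/s_a)^{1/2}\big)$, the product over pairs of the same color.

For irrational $\epsilon$, the \emph{window} $\cW_\epsilon$ consists of the $\phi\in\cF$ such that all exponents of $\sD\phi$ lie in $Z+\epsilon\mathbf 1$, where $\mathbf 1=(1,\dots,1)$. It is a finitely generated $R$-module. An equivalent condition is
\begin{equation}\label{win}
\ord_S\phi\ge\epsilon|k|-c(k)/2,\qquad\deg_S\phi\le\epsilon|k|+c(k)/2\qquad\text{for all $S$ of size $k$.}
\end{equation}
Let $\cU_\epsilon\subset\cC_0$ be the span of the $F*\phi$ with $F\in\cH_k$ homogeneous and $\ord_S(FA_S)>\epsilon|k|-c(k)/2$.

\begin{lemma}\label{lem:win}
\begin{enumerate}
\item The window $\cW_\epsilon$ spans $\cF/\cC_0$ over $R$ and $\cB$ over $\Bbbk$. Over $R[q^{\pm1/2}]((z))$ it spans the quotient by $\cC_{\sz,q}$.
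\item $\cW_\epsilon\subset\cW_{\epsilon+n}+\cU_\epsilon$ for all integers $n\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\phi\in\cF$, and measure exponents from $\epsilon\mathbf 1$. Let $r$ be minimal such that the exponents of $\sD\phi$ lie in $rZ$, and suppose $r>1$. Call a nonempty $S$ \emph{tight} for an exponent $\chi$ if $\chi(S)=\pm rb(S)/2$. As $\epsilon$ is irrational, $r$ determines the sign. We treat the sign $+$; the other case is symmetric.

Among the sets that are tight for some exponent of $\sD\phi$, choose $S$ with the most elements, and let $k$ be its size. Divide the leading coefficient of $\phi$ as $s_S\to\infty$ by that of $A_S$, which is an invertible monomial. By Lemma \ref{lem:words}(2) the result is $\sum F\otimes\phi'$, with all $F$ homogeneous of one degree. Let $\upsilon$ be the limit of $B_S/A_S$, and put
\[
\phi_+=\phi-\sum F*\phi',\qquad\phi_-=\phi-\upsilon^{-1}\sum\phi'*F .
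\]
After multiplication by $\sD$, the term indexed by $S$ in either subtracted sum is
\[
\Phi_S\prod_h(1-m_hs^{-u_h}),\qquad m_h\in R .
\]
Here $\Phi_S$ is the part of $\sD\phi$ for which $S$ is tight, and $h$ runs over the edges leaving $S$, oriented outwards.

Write an exponent of $\Phi_S$ as $\chi=\sum c_hu_h$ with $|c_h|\le r/2$. A set is tight exactly when $c_h=r/2$ on all its outgoing edges. So the tight sets of $\chi$ are closed under union, and by maximality they lie in $S$.

Now subtract from $\chi$ a nonempty collection of the $u_h$ leaving $S$. The corresponding coefficients become $r/2-1\in(-r/2,r/2)$, so the new exponent lies in $rZ$. None of these edges can cross a tight set of the new exponent. Such a set is therefore tight for $\chi$ and strictly contained in $S$.

It follows that $\phi_\pm$ have no tight sets in the orbit $\fS S$, and that all their new tight sets have fewer elements. After finitely many steps $r$ decreases, and $r$ takes only finitely many values below any bound. Iterating $\phi\mapsto\phi_+$ proves the claim for $\cC_0$. For the other two claims use
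\[
(1-\upsilon\sz^kq^{j})\,\phi\equiv\phi_+-\upsilon\sz^kq^{j}\phi_-\pmod{\cC_{\sz,q}},\qquad j=\nu\cdot k/2-\deg F .
\]
The factor on the left is invertible in $R[q^{\pm1/2}]((z))$, and for $q=1$ it is invertible in $\Bbbk$.

(2) The window changes only when its parameter crosses a discrete set of rational numbers. Let $\epsilon_0>\epsilon$ be one of them. Reduce an element of the window just below $\epsilon_0$ to the window just above, using the steps $\phi\mapsto\phi_+$. The initial $r$ is as close to $1$ as we wish, so all exponents that occur stay in $Z+\epsilon_0\mathbf 1$. Hence every subtracted term has $\ord_S(FA_S)\ge\epsilon_0|k|-c(k)/2$, and lies in $\cU_\epsilon$.
\end{proof}

\section{Bethe Strings and the Euler Pairing}\label{sec:str}

Define an antilinear ring involution by
\begin{equation}\label{bar}
\bar s=1/s,\quad\overline{\hbar^{1/2}}=\hbar^{1/2},\quad\bar t_e=\hbar/t_e,\quad\bar\sa=1/(\hbar\sa),\quad\bar z=1/z .
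\end{equation}
Unitary parameters are among its real points. Up to monomials, it exchanges $\zeta(x|y)$ with $\zeta(y|x)$ and $P(x)$ with $P(x/\hbar)$. It inverts $\sz^kB_S/A_S$. So it preserves $\cF$ and $\cC_{\sz,1}$, acts on $\cB$, and maps $\cW_\epsilon$ to $\cW_{-\epsilon}$.

In this section we evaluate all functions at a unitary point $t$. Then $\zeta^+(x|y)$ can vanish only if $|x|=\hbar^{-1/2}|y|$.

\subsection{The String Pairing}
A \emph{string} of length $m$ and center $c$ consists of $m$ variables of one color with values $y_j=c\,\hbar^{j-(m+1)/2}$, $1\le j\le m$. Let $\lambda$ run over the ways to divide the variables into strings, up to $\fS$. Let $\operatorname{Aut}\lambda$ be the group that permutes strings of equal color and length.

The operation $\res_\lambda$ multiplies a function by $1-\hbar y_j/y_{j+1}$ for all consecutive members of strings, and then substitutes the strings. Put $\varpi=\Delta\Delta_\hbar/e(M)$ and
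\begin{equation}\label{pl}
\langle\phi,\phi'\rangle=\sum_\lambda\frac1{|\operatorname{Aut}\lambda|}\int\res_\lambda(\phi\phi'\varpi).
\end{equation}
Each center is integrated over the unit circle with Haar measure. We write $\Phi=\Delta_\hbar\phi$, so that
\[
\phi\phi'\varpi=\frac{\Phi\Phi'}{e(M)}\cdot\frac\Delta{\Delta_\hbar}.
\]

\begin{lemma}\label{lem:pos}
The integrands in \eqref{pl} are regular on the contours. Moreover $\langle\phi,\bar\phi\rangle>0$ unless $\phi$ vanishes at $t$.
\end{lemma}

\begin{proof}
A term of $\Phi$ contains the factor $1-\hbar s_a/s_b$ unless $s_a$ lies in an earlier block than $s_b$. So it survives the substitution only if the blocks strictly increase along every string.

Let $y'$ be a variable outside the string $y$. A surviving term contains $\zeta^+(y_j|y')$ or $\zeta^+(y'|y_{j+1})$ for each $j<m$, and these are equal by \eqref{sym}. In the same way it contains $P(y_j)$ or $P(y_{j+1}/\hbar)$. These factors are prime to the denominators $1-y_j/y'$, because their zeros have different moduli. Hence the specialization of $\Phi$ is divisible by
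\begin{equation}\label{wheel}
\prod_{j<m}P(y_j)\qquad\text{and}\qquad\prod_{j<m}\prod_{j'\le m'}\zeta^+(y_j|y'_{j'}),
\end{equation}
simultaneously for all strings $y$ and all unordered pairs of strings $y,y'$. In each pair we name the strings so that their lengths satisfy $m\ge m'$.

After we cancel these factors from both $\Phi$ and $\Phi'$, the nonconstant factors of $e(M)$ that remain are, up to monomials,
\[
P(y_m)P(y_1/\hbar)\qquad\text{and}\qquad\prod_{j'}\zeta^+(y_m|y'_{j'})\,\zeta^+(y_1/\hbar\,|y'_{j'}).
\]
So $\Phi\Phi'/e(M)$ is regular as long as
\begin{equation}\label{annulus}
\hbar^{-1/2}<|c|<\hbar^{1/2},\qquad\hbar^{-1/2}<|c/c'|<\hbar^{1/2}\qquad\text{for all centers }c,c' .
\end{equation}
For two strings of the same color, the factor $\Delta/\Delta_\hbar$ telescopes to a constant times
\begin{equation}\label{vec}
\frac{(y_1-y_1')(y_m-y'_{m'})}{(y_1-\hbar y'_{m'})(\hbar y_m-y'_1)} .
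\end{equation}
Its poles have $|c/c'|=\hbar^{\pm(m+m')/2}$. This proves regularity.

A string with $|c|=1$ is invariant under reflection in the unit circle. So $\Phi\bar\Phi$ specializes to a squared modulus. The same holds for $e(M)=e(\Rep)\overline{e(\Rep)}$, and for the factors of $\Delta/\Delta_\hbar$ between two strings. Inside a string of length $m$, the numerator of $\Delta/\Delta_\hbar$ and the nonvanishing part of its denominator each have $m(m-1)/2$ negative factors. Thus all integrands of $\langle\phi,\bar\phi\rangle$ are nonnegative. The term in which all strings have length one is positive unless $\phi=0$.
\end{proof}

\subsection{Moving the Contours}
Let $x$ be a single variable of color $i$, and let $y$ denote all the others. For a Laurent polynomial $f(x)$, let $\partial_f\phi'$ be the constant term at $x=0$ of
\[
f(x)\,\phi'(x,y)\,A_{\{x\}}\,\varpi(x,y)/\varpi(y).
\]
By Lemma \ref{lem:words}(2) it is a sum of words in $y$.

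\begin{lemma}\label{lem:adj}
$\langle f*\phi,\phi'\rangle=\langle\phi,\partial_f\phi'\rangle$.
\end{lemma}

\begin{proof}
Up to a constant and a monomial, the function $g=f(x)\phi(y)A_{\{x\}}\phi'\varpi$ equals
\[
f(x)\cdot\frac{\Phi(y)\,\Phi'(x,y)}{e(M)(y)\,P(x/\hbar)\,\zeta^+(y|x)}\cdot\frac{\Delta(y)}{\Delta_\hbar(y)}\prod_{b\text{ of color }i}\frac{1-x/y_b}{1-\hbar x/y_b}.
\]
The right-hand side of the lemma is the sum, over string configurations of $y$, of the integrals of $\res g$ with $x$ on a small circle. We enlarge this circle to the unit circle.

By \eqref{wheel}, $\Phi'$ cancels $\zeta^+(y_j|x)$ for all members of each string except the last. So the first fraction is regular for $0<|x|<\hbar^{1/2}$. Along a string, the last product telescopes to $(1-x/y_m)/(1-\hbar x/y_1)$. Thus we cross only the poles $x=y_1/\hbar$, one for each string $\sigma$ of color $i$. The residue of $dx/(x(1-\hbar x/y_1))$ there is $-1$.

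We obtain the integral over $|x|=1$, plus one term for each $\sigma$. That term is the integral of $\res_\lambda g$, where $\lambda$ is obtained by prolonging $\sigma$ by $x$. The prolonged string has center of modulus $\hbar^{-1/2}$, and we move this center to the unit circle.

No pole is met on the way. The first fraction is regular on the initial contour, as we just saw. It is regular afterwards by \eqref{annulus}, whose proof applies to the part of $f*\phi$ with $x$ in the first block. For another string $y'$ of color $i$, the pole $1-\hbar x/y'_1=1-y_1/y'_1$ is canceled by \eqref{vec}. The poles of \eqref{vec} are not reached, since the old center of $\sigma$ moves only from modulus $1$ to $\hbar^{1/2}$.

On the left-hand side, a term of $f*\phi$ contributes to $\res_\lambda$ only if $x$ is the first member of a string. Deleting $x$ matches configurations having a marked string of color $i$ with the terms found above, and it preserves automorphism groups. So the two sides agree.
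\end{proof}

\begin{lemma}\label{lem:van}
If $F\in\cH_k$ is homogeneous and $\ord_S(FA_S\phi')+c(k)>0$, then $\langle F*\phi,\phi'\rangle=0$. In particular $\langle\cU_\epsilon,\cW_{-\epsilon}\rangle=0$.
\end{lemma}

\begin{proof}
We first show that at $t$ the space $\cH_k$ is spanned by words whose blocks are single variables. These words span a finitely generated $\Lambda_k$-module. It suffices to show, for every $k$, that its completion at each point contains $1$.

Order the coordinates of the point by nonincreasing modulus. Near this ordered point, $\prod_{a<b}\zeta(s_a|s_b)$ is a unit divided by $\prod(1-s_b/s_a)$, the product over equal coordinates of the same color. Take $f$ to be the inverse of the unit near this ordering, and zero near the other orderings. The resulting word is the sum of $\prod(1-s_b/s_a)^{-1}$ over the stabilizer of the point, which is $1$.

So we may assume that $F=f_1*\dots*f_n$ for monomials $f_j$. Then $\partial_{f_n}\cdots\partial_{f_1}\phi'$ is the iterated constant term of
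\[
\prod_jf_j(x_j)\prod_{j<l}\zeta(x_j|x_l)\cdot A_S\,\phi'\,\varpi(x,y)/\varpi(y),\qquad x=s_S .
\]
Since $\ord_S\varpi=c(k)$, every monomial in the expansion has positive total degree in $x$. The constant term is zero, and Lemma \ref{lem:adj} applies. The last claim follows from \eqref{win}.
\end{proof}

\subsection{The Euler Characteristic}
We restrict elements of $\cF$ to $X_+$ by \eqref{restr}. At a unitary point, the weights of all nonconstant monomials on $M$ have modulus less than one. So Euler characteristics are regular there.

\begin{proposition}\label{prop:euler}
At every unitary point,
\[
\chi(X_+,\omega\omega')=\kappa\,\langle\omega,\omega'\rangle,\qquad\omega\in\cW_\epsilon,\quad\omega'\in\cW_{-\epsilon}.
\]
Consequently $\cW_\epsilon\to K_\sT(X_+)$ is an isomorphism of $R$-modules.
\end{proposition}

\begin{proof}
Let $\tau,\tau'\in\Lambda$. Only strings of length one contribute to $\langle\tau\det^n,\tau'\rangle$. By Weyl's integration formula, $\kappa$ times this number is the character of
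\[
\big(\CC[M]\otimes e(\hbar\g)\,\tau\tau'\textstyle\det^n\big)^G .
\]
For $n\gg0$ this character equals $\chi(\widetilde X_+,e(\hbar\g)\tau\tau'\det^n)=\chi(X_+,\tau\tau'\det^n)$, by Serre's theorem.

Write $\omega$ and $\omega'$ as elements of $\Lambda+\cC_0$. By Lemma \ref{lem:van} and the symmetry of \eqref{pl}, the parts in $\cC_0$ do not contribute to $\langle\omega\det^n,\omega'\rangle$ for $n\gg0$. The windows are finitely generated, so for one large $n$ the formula holds on $\cW_{\epsilon+n}\times\cW_{-\epsilon}$. Both sides vanish on $\cU_\epsilon\times\cW_{-\epsilon}$. Lemma \ref{lem:win}(2) now gives the formula.

The map $\cW_\epsilon\to K_\sT(X_+)$ is onto by Lemma \ref{lem:win}(1). If $\omega$ is in its kernel, then $\langle\omega,\bar\omega\rangle=0$ at all unitary points. By Lemma \ref{lem:pos} and Zariski density, $\omega=0$.
\end{proof}

\section{Computation of the Quantum K-theory Ring}\label{sec:ring}

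\subsection{Bare Vertex}
As in \cite{KPSZ}, for $m\in\ZZ$ put
\[
\{\xi\}_m=\frac{(\hbar/\xi;q)_m}{(q/\xi;q)_m}\,(-q^{1/2}\hbar^{-1/2})^m .
\]
For a cocharacter $d$ let $E_d=\prod_\xi\{\xi\}_{\langle\xi,d\rangle}\prod_\alpha\{\alpha\}^{-1}_{\langle\alpha,d\rangle}$, where $\xi$ runs over the weights of $\Rep$ and $\alpha$ over the roots of $G$. For $\phi\in\cF$ define
\begin{equation}\label{cV}
\cV(\phi)=\kappa\sum_dz^{\bar d}\,\Delta_\hbar(s)\,E_d\,\phi(q^{-d}s)\Big|_{\widetilde X}.
\end{equation}
Here we expand at $q=0$ or at $q=\infty$, and we sum over each $\fS$-orbit of $d$ before restricting.

Up to a monomial, the factors of $E_d$ that do not involve $q$ form the product $e(M_{<0})/\big(e(\g_{<0})e(\hbar\g_{<0})\big)$. The denominator $e(\hbar\g_{<0})$ and the $q$-independent denominators of $\phi(q^{-d}s)$ are canceled by $\Delta_\hbar(s)$. So every coefficient of an orbit sum has the form \eqref{push}. Only effective $d$ contribute, and \eqref{cV} is a well-defined series.

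\begin{lemma}\label{lem:vertex}
We have $\cV(\tau)=\iota_*V^{(\tau)}$ for $\tau\in\Lambda$, and $\cV(\cC_{\sz,q})=0$.
\end{lemma}

\begin{proof}
A $\CC^\times_q$-fixed quasimap that is nonsingular at $\infty$ has bundle $\bigoplus\mathcal O(d_a)$, with fiber $q^{-d}s$ at $0$. It is determined by its value at $\infty$, which lies in $M_{\ge0}$. So the fixed locus of type $d$, with its fixed obstruction theory, is the zero locus of the moment map in $M^{ss}_{\ge0}/G_{\ge0}$, viewed as a section of $\hbar\g_{\ge0}$.

By \eqref{push}, the direct image of its virtual class in $\widetilde X$ contributes $e(M_{<0})e(\hbar\g_{\ge0})/e(\g_{<0})$. The virtual normal bundle is the moving part of the cohomology of $M-\g-\hbar\g$ on $\mathbb P^1$. Together with $\mathscr K_{\rm vir}^{1/2}$ it supplies the remaining factors of $E_d$, as in \cite[Section 3.1]{KPSZ}. The product is $e(\hbar\g)E_d$, which proves the first claim.

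For $S$ of size $k$ and $d'=d+1_S$, the definition of $\{\xi\}_m$ gives
\[
z^kE_{d'}\,A_S(q^{-d'}s)=\sz^kq^{\nu\cdot k/2}\,E_d\,B_S(q^{-d}s).
\]
Apply $\cV$ to \eqref{comm}, and group the terms by $\fS$-orbits of pairs $(d,S)$. Each group again has the form \eqref{push}, so only finitely many are nonzero in each degree. The group of $(d',S)$ in the first sum cancels the group of $(d,S)$ in the second.
\end{proof}

\begin{lemma}\label{lem:lift}
Suppose that $\phi\in\cF$ and $\tau\in\Lambda\otimes\Bbbk$ have the same image in $\cB$. Then there is $\tau_q\in\Lambda[q^{\pm1/2}]((z))$ with $\tau_1=\tau$ and $\iota_*V^{(\tau_q)}=\cV(\phi)$.
\end{lemma}

\begin{proof}
Deforming the commutators gives $\phi\equiv\tau+(q^{1/2}-1)\psi$ modulo $\cC_{\sz,q}$, with $\psi\in\cF\otimes\Bbbk[q^{\pm1/2}]$. By Lemma \ref{lem:words}(3),
\[
\cF=\Lambda+\sum_{\theta\cdot k>0}\cH_k*\Lambda_{\bv-k}+\sum_{\theta\cdot k<0}\Lambda_{\bv-k}*\cH_k .
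\]
By \eqref{comm}, each element of the last two sums is congruent to an element of positive $\theta$-degree in $z$. Iterating, we write $\psi$ as an element of $\Lambda[q^{\pm1/2}]((z))$ plus a $z$-adically convergent sum of commutators. Now apply Lemma \ref{lem:vertex}.
\end{proof}

\subsection{The Ring and Its Trace}

\begin{proposition}\label{prop:ring}
The map $\cW_\epsilon\otimes\Bbbk\to\cB$ is bijective. For every $\theta$, the map $\tau\mapsto\hat\tau$ induces a ring isomorphism $\cB\otimes_\Bbbk R((z))\cong QK_\sT(X)$.
\end{proposition}

\begin{proof}
If $\tau$ vanishes in $\cB$, then Lemma \ref{lem:lift} with $\phi=0$ gives $V^{(\tau_q)}=0$. By (Q2), $\hat\tau=0$. So Lemma \ref{lem:win}(1) and (Q1) give surjections
\[
\cW_\epsilon\otimes R((z))\to\cB\otimes_\Bbbk R((z))\to QK_\sT(X).
\]
The outer modules are free of rank $N$, by Proposition \ref{prop:euler} and (K2). So both maps are bijective. The first claim follows because $\Bbbk\subset R((z))$.
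\end{proof}

Thus $QK_\sT(X)$ has a basis in which its structure constants are regular at all nonresonant parameters. By its specialization at such a point we mean the fiber $\cB_{t,z}$.

\begin{proposition}\label{prop:unit}
If $(t,z)$ is unitary and nonresonant, then $\cB_{t,z}\cong\CC^N$, and the involution \eqref{bar} acts by complex conjugation on each factor.
\end{proposition}

\begin{proof}
Take $X=X_+$. By Lemma \ref{lem:lift} with $\phi=0$, the functional $\ell$ of (Q3) descends to $\cB$. We claim that
\begin{equation}\label{nocorr}
\ell(\omega\cdot\omega')=\chi(X_+,\omega\omega'),\qquad\omega\in\cW_\epsilon,\quad\omega'\in\cW_{-\epsilon},
\end{equation}
where the product on the left is taken in $\cB$.

Put $n(d)=\sum_\xi|\langle\xi,d\rangle|-\sum_\alpha|\langle\alpha,d\rangle|$. Then $E_d$ has order $n(d)/2$ at $q=0$ and degree $-n(d)/2$ at $q=\infty$. By the definition of the window, $\omega(q^{-d}s)$ has order at least $-\epsilon|\bar d|-n(d)/2$ and degree at most $-\epsilon|\bar d|+n(d)/2$. So the coefficient of $z^D$ in $\cV(\omega)$ has order at least $-\epsilon|D|$ and degree at most $-\epsilon|D|$. The same bounds hold for $\cV(\omega')$ after $q\mapsto q^{-1}$.

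Apply (Q3) to the descendants that Lemma \ref{lem:lift} provides for $\omega$ and $\omega'$. Since $\iota_*$ is injective, their vertices satisfy these bounds. The coefficient of $z^D$ is then a Laurent polynomial in $q^{1/2}$ all of whose exponents equal $-\epsilon|D|$. As $\epsilon$ is irrational, it vanishes for $D>0$. The term $D=0$ gives \eqref{nocorr}.

Both windows span $\cB$, so \eqref{nocorr} shows that $\ell$ is rational and regular at $(t,z)$. By Proposition \ref{prop:euler} and Lemma \ref{lem:pos}, the form $\ell(x\bar y)$ on $\cB_{t,z}$ is positive semidefinite. It is nondegenerate by \eqref{diag}, hence positive definite.

The adjoint of multiplication by $x$ is multiplication by $\bar x$. So $\cB_{t,z}$ acts faithfully on itself by commuting normal operators, and the proposition follows.
\end{proof}

\section{The tRS Phase Space}\label{sec:tRS}

\subsection{Two Lagrangian Subvarieties}\label{sub:phase}
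The phase space $\cM_n$ of the $n$-body tRS model consists of the pairs $(\sX,\sL)\in GL_n\times GL_n$ such that $\sL\sX-\hbar\sX\sL$ has rank one, up to conjugation. For $\hbar$ not a root of unity it is a smooth symplectic variety of dimension $2n$ \cite{Ob}.

Let $Q(u)$ be monic of degree $n$ with $Q(0)\ne0$, and let $p(u)$ have degree less than $n$ and be prime to $Q$. On $\CC[u]/Q$ define
\begin{equation}\label{chart}
\sX f=uf(u),\qquad\sL f=p(u)f(\hbar u)\qquad(\deg f<n).
\end{equation}
The operator $\sL\sX-\hbar\sX\sL$ kills $1,\dots,u^{n-2}$ and sends $u^{n-1}$ to $p(u)(\hbar^nQ(u)-Q(\hbar u))\ne0$.

Conversely, suppose that the covector of the rank one operator is cyclic for $\sX$. Identify the vector space with $\CC[u]/Q$ so that this covector is the coefficient of $u^{n-1}$. Then \eqref{chart} holds with $p=\sL(1)$. So the pairs $(Q,p)$ form an open chart of $\cM_n$.

If $Q$ has distinct roots $s_a$, these are the positions, and $p_a=p(s_a)$ are the momenta. The symplectic form is $\sum d\log p_a\wedge d\log s_a$, and the Hamiltonians are
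\[
\operatorname{Tr}\Lambda^r\sL=\hbar^{r(r-1)/2}\sum_{|S|=r}\ \prod_{a\in S,\,b\notin S}\frac{\hbar s_a-s_b}{s_a-s_b}\prod_{a\in S}p_a .
\]
Let $\cM=\prod_i\cM_{\bv_i}$, regarded as a family over $\Spec R$.

\begin{definition}
The subvariety $\cN_z\subset\cM$ is given by $p_i(u)=\sz_i$ for all $i$, and $\cN$ is the family of these subvarieties over $\Spec\Bbbk$. The subvariety $\cL\subset\cM$ is the reduced closure of the graph
\[
\cL^\circ=\{\,s\text{ nonsingular},\ \ p_a=A_a/B_a\text{ for all }a\,\}.
\]
\end{definition}

On $\cN_z$ the Lax matrix $\sL_i$ has eigenvalues $\sz_i,\hbar\sz_i,\dots,\hbar^{\bv_i-1}\sz_i$. So $\cN_z$ is a Lagrangian inside a level set of the Hamiltonians. The form $\sum\log(A_a/B_a)\,d\log s_a$ is closed, because $\zeta(s_a|s_b)/\zeta(s_b|s_a)$ depends only on $s_a/s_b$. So each fiber $\cL^\circ_t$ is Lagrangian. The intersection $\cL^\circ\cap\cN_z$ consists of the nonsingular solutions of the Bethe equations.

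\subsection{Polynomial Twists}
Near $\cN$ write
\[
p_i(u)=\sz_i\Big(1+\sum_{j=1}^{\bv_i-1}\beta_{i,j}u^j\Big),
\]
so that $\cN$ is given by $\beta=0$. The $\Lambda\otimes\Bbbk[\beta]$-module
\[
\cE=\big(\cF\otimes\Bbbk[\beta]\big)/\cC_{p,1}
\]
defines a coherent sheaf on a neighborhood of $\cN$ in $\cM$. Its restriction to $\cN$ is $\cB$.

\begin{lemma}\label{lem:flat}
For every $n$, the module $\cE/(\beta)^n\cE$ is free of rank $N$ over $\Bbbk[\beta]/(\beta)^n$.
\end{lemma}

\begin{proof}
The window $\cW_\epsilon$ spans this module by Nakayama's lemma. To see that there are no relations, we restore $q$. Take $\theta=(1,\dots,1)$ and put $A_0=R[q^{\pm1/2}]((z))$ and $A=A_0[\beta]/(\beta)^n$.

We have $\cV(\omega)=\iota_*(\omega|_{X_+})+O(z)$. By Lemma \ref{lem:win}(1), Proposition \ref{prop:euler} and Lemma \ref{lem:vertex}, the module $(\cF\otimes A_0)/\cC_{\sz,q}$ is therefore free of rank $N$.

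Write $\log(p_i/\sz_i)=\sum_{j\ge1}b_{i,j}u^j$, which is a finite sum over $A$. After inverting the elements $1-q^j$, put
\[
g_i(u)=\exp\sum_j\frac{b_{i,j}u^j}{1-q^{-j}},\qquad\text{so that}\qquad p_i(u)=\sz_i\,\frac{g_i(u)}{g_i(u/q)} .
\]
Multiplication by $\prod_ag(s_a)$ carries $\cC_{\sz,q}$ onto $\cC_{p,q}$. So the target of the surjection $\cW_\epsilon\otimes A\to(\cF\otimes A)/\cC_{p,q}$ becomes free of rank $N$ after this localization. The elements $1-q^j$ are not zero divisors, so the surjection is bijective. Setting $q=1$ shows that a basis of $\cW_\epsilon$ remains independent over $R((z))[\beta]/(\beta)^n$.
\end{proof}

By Lemma \ref{lem:cyc}, $\cE$ is generated by $1$ near $\cN$. It is thus the structure sheaf of a closed subscheme $\cL'$ of an open neighborhood of $\cN$. By Lemma \ref{lem:flat} and the local criterion of flatness, we can shrink the neighborhood so that $\cL'$ is flat and quasi-finite over $\Spec\Bbbk[\beta]$. Then $\cL'$ is Cohen-Macaulay and flat over $R$. Its fibers $\cL'_t$ are Cohen-Macaulay of pure dimension $|\bv|$.

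Over nonsingular $s$ we have $\cF=\Lambda$, and $\cC_{p,1}$ is generated \'etale locally by the functions $A_S-p(s_S)B_S$. So $\cL'$ coincides there with $\cL^\circ$, as a scheme.

\subsection{Singular Solutions}

\begin{lemma}\label{lem:dim}
If $t$ is tame, the part of $\cL'_t$ over singular $s$ has dimension less than $|\bv|$.
\end{lemma}

\begin{proof}
Join two variables if a factor in the numerator or denominator of $\zeta(s_a|s_b)$ or $\zeta(s_b|s_a)$ vanishes. Call the connected components \emph{clusters}. A cluster is \emph{anchored} if $P(s_a)P(s_a/\hbar)=0$ for one of its members, and \emph{free} otherwise.

For a given set of vanishing factors, $s$ varies in dimension at most the number of free clusters. For fixed $s$, the space $\prod_i\CC[u]/Q_i$ of all $p$ has dimension $|\bv|$ and is a product over the clusters. It is therefore enough to show two things: every cluster imposes at least one condition on its factor, and a free cluster with more than one member imposes at least two.

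By flatness of the analytic local ring, we may allow holomorphic germs as coefficients in \eqref{comm}. A commutator that is itself holomorphic at a point of $\cL'$ must vanish there.

\emph{Step 1.} Let $S$ be a free cluster. Then $A_S$ and $B_S$ are holomorphic and nonzero. Take the coefficient equal to $1$ near $s_S$ and to $0$ near the other subsets. This gives
\begin{equation}\label{total}
p(s_S)=A_S/B_S .
\end{equation}

\emph{Step 2.} For $x$ of color $i$ put $Y_i(x)=P(x)\zeta(x|s)$. For generic $s$, the form $Y_i\,dx/x$ has residues $\eta A_a$ at $x=s_a$ and $-\eta B_a$ at $x=s_a/\hbar$. Here $s_a$ has color $i$, and $\eta=(1-\hbar)^{-1}\prod(1-1/t_e)(1-\hbar/t_e)$, the product over the loops at $i$.

Let $x_1,\dots,x_r$ be a maximal progression of roots of $Q_i$ with $x_{j+1}=\hbar x_j$, and put $x_0=x_1/\hbar$. Take any germ $g$ at $x_r$. Extend it to $x_{r-1},\dots,x_0$ by the rule $g(x/\hbar)=p_i(x)g(x)$, and by zero to the other roots of $Q_i$. Then
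\[
\eta\sum_{a\text{ of color }i}g(s_a)\big(A_a-p(s_a)B_a\big)=\sum_{j=0}^r\oint_{x_j}g\,Y_i\,\frac{dx}{2\pi\sqrt{-1}\,x}.
\]
The right-hand side is holomorphic, so it vanishes on $\cL'$. As $g$ is arbitrary, the function
\begin{equation}\label{chain}
\sum_{j=0}^rp_i(x)\,p_i(x/\hbar)\cdots p_i(x/\hbar^{j-1})\,Y_i(x/\hbar^j)
\end{equation}
is regular at $x_r$. Suppose that $Y_i$ has a pole at one of $x_0,\dots,x_r$. The most singular coefficient of \eqref{chain} then gives a nontrivial equation
\begin{equation}\label{lead}
\sum_{j\in J}c_j\,p_i(x_r)\cdots p_i(x_{r-j+1})=0,\qquad c_j\ne0,
\end{equation}
where $J$ is the set of $j$ for which the pole at $x_{r-j}$ has maximal order.

\emph{Step 3.} Every cluster contains a progression with a pole. Indeed, by tameness $\zeta^+(x|y)=0$ implies $|x|<|y|<|\hbar x|$. Let $s_+$ and $s_-$ be members of the cluster with largest and smallest modulus. No factor $\zeta^+(x|s_b)$ vanishes at $x=s_+$ or at $x=s_-/\hbar$, since $s_b$ would belong to the cluster. So the appropriate $Y_i$ has a pole at one of these two points, unless $s_+=\sa$ and $s_-=\hbar\sa'$ for some framing weights. That would give $|\hbar\sa'|\le|\sa|$, contrary to tameness. Thus every cluster imposes a condition \eqref{lead}.

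\emph{Step 4.} Let $S$ be a free cluster, and suppose that the hypersurfaces \eqref{total} and \eqref{lead} have a common component. The values of $p$ at the distinct roots of each color are independent variables. Each irreducible factor of \eqref{total} is a binomial that involves all of them, with exponents proportional to the multiplicities of the roots. The polynomial \eqref{lead} has degree at most one in each variable.

Hence $S$ is the single progression $x_1,\dots,x_r$, all its roots have the same multiplicity $m$, and $J=\{0,r\}$. By tameness the numerator of $Y_i$ does not vanish at any $x_j$. So the poles at $x_0,\dots,x_r$ have orders $m,2m,\dots,2m,m$, which forces $r=1$. In that case the regularity of \eqref{chain} determines $p_i$ modulo $(x-x_1)^m$. This gives $m$ conditions, and $m$ is the number of members of $S$.
\end{proof}

\subsection{The Main Theorems}
Let $\mathbf Q_i(u)=\sum_j(-1)^ju^{\bv_i-j}\widehat{\Lambda^jV_i}$ be the Baxter operators.

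\begin{theorem}\label{th:main}
Let $X$ be any Nakajima variety as in Section \ref{sec:QK}.
\begin{enumerate}
\item The scheme-theoretic intersection $\cL\cap\cN$ is finite and flat of degree $N=\dim H^*(X)$ over $\Spec\Bbbk$. There is a ring isomorphism
\[
\mathcal O(\cL\cap\cN)\otimes_\Bbbk R((z))\cong QK_\sT(X),\qquad\det(u-\sX_i)\mapsto\mathbf Q_i(u).
\]
\item Near $\cN$, the variety $\cL$ is Cohen-Macaulay and flat over $R$.
\item If $t$ is tame, then near $\cN$ the fiber $\cL_t$ is the reduced closure of $\cL^\circ_t$.
\end{enumerate}
\end{theorem}

\begin{proof}
By flatness, every irreducible component of $\cL'$ dominates $\sT$. So it has a nonempty fiber of dimension $|\bv|$ over some tame point. By Lemma \ref{lem:dim} it meets $\cL^\circ$.

Thus $\cL'$ is generically reduced. Being Cohen-Macaulay, it is reduced, and so $\cL'=\cL$ near $\cN$. This proves (2). The same argument applied to $\cL'_t$ proves (3). Finally $\mathcal O(\cL\cap\cN)=\cE/(\beta)\cE=\cB$, and (1) follows from Proposition \ref{prop:ring}.
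\end{proof}

\begin{corollary}\label{cor:eig}
Let $(t,z)$ be nonresonant, and let $Q_i$ be monic polynomials of degrees $\bv_i$ with $Q_i(0)\ne0$. The following are equivalent.
\begin{enumerate}
\item The $Q_i$ are joint eigenvalues of the Baxter operators at $(t,z)$.
\item There are points $t^{(n)}\to t$, and nonsingular configurations $s^{(n)}$ tending to the roots of the $Q_i$, with the following property. For each $i$, the polynomial of degree less than $\bv_i$ that takes the values $A_a/B_a$ at the points $s^{(n)}_a$ of color $i$ tends to the constant $\sz_i$.
\end{enumerate}
If $t$ is tame, one can take $t^{(n)}=t$. The multiplicity of the eigenvalue is the intersection multiplicity of $\cL_t$ and $\cN_z$.
\end{corollary}

\begin{proof}
The Zariski closure of $\cL^\circ$ is its closure in the classical topology, and the same holds for $\cL^\circ_t$. Since $\cL_t$ is Cohen-Macaulay and $\cN_z$ is smooth, the intersection multiplicity is the length of the local ring of $\cB_{t,z}$.
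\end{proof}

\begin{theorem}\label{th:trans}
Let $(t,z)$ be unitary. Suppose that $z^k\ne1$ for each $0<k\le\bv$ with $c(k)=0$.
\begin{enumerate}
\item The closure of $\cL^\circ_t$ meets $\cN_z$ in exactly $N$ points. It is smooth at these points, and the intersection is transversal.
\item The Baxter operators are diagonalizable with simple joint spectrum. The multiset of roots of each eigenvalue $Q_i(u)$ is invariant under reflection in the unit circle.
\end{enumerate}
If the quiver is of finite or affine type and $\bw-C\bv\ge0$, the condition on $z$ is vacuous.
\end{theorem}

\begin{proof}
Since $|z_i|=1$ and $\hbar>1$, the condition says that $(t,z)$ is nonresonant. Part (2) is Proposition \ref{prop:unit}.

By Theorem \ref{th:main}, $\cL_t\cap\cN_z=\Spec\cB_{t,z}$ consists of $N$ reduced points. The $|\bv|$ equations of $\cN_z$ therefore generate the maximal ideal in the $|\bv|$-dimensional local ring of $\cL_t$ at each of them. This proves (1).

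Finally, $c(k)=k\cdot(\bw-C\bv)+k\cdot Ck$. In finite or affine type the last term is positive unless $Ck=0$. If $Ck=0$, then $k$ is supported on entire connected components of the quiver. Each component carries a framing because $X\ne\emptyset$, so $c(k)=k\cdot\bw>0$.
\end{proof}

\noindent{\bf Example.} Let $X=T^*Gr(2,n)$ with $n\ge4$, and let all framing weights equal $\sa$. The pair $\{\sa,\hbar\sa\}$ solves the Bethe equations with cleared denominators for every $z$. Put $s_1=\sa(1+\delta_1)$ and $s_2=\hbar\sa(1+\delta_2)$. On $\cL^\circ_t$,
\[
p_1=\Big(\frac{s_1-\sa}{s_1-\hbar\sa}\Big)^n\frac{s_1-\hbar s_2}{\hbar s_1-s_2}.
\]
This has a finite nonzero limit only if $\delta_1-\delta_2$ is of order $\delta_1^n$, and any such limit can be attained. Then $\delta_1/\delta_2\to1$ and $p_1p_2\to(-\hbar)^{-n}$. So for unitary parameters the pair is an eigenvalue exactly when $z^2=(-1)^n$. For the periodic chain this says that $n$ is even, as found for the XXX chain in \cite{NW}.

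\medskip
\noindent{\bf Remark.} For $X=T^*\mathbb Fl_n$, the positions and momenta of \cite{KPSZ} are monomials in the K\"ahler parameters and the quantum tautological line bundles. Their Lagrangian is thus the image of $\cL\cap\cN$ under the functions $z_i$ and $\det\sX_i$.

\medskip
\noindent{\bf Remark.} For general $t$ the closure has to be taken in the family. For the Jordan quiver with $t_e=1$ we have $\zeta=1$. If $\bw=1$ and $\bv\ge2$, the closure of $\cL^\circ_t$ then misses $\cN_z$, and the whole intersection lies on other components of $\cL_t$.

\medskip
\noindent{\bf Remark.} The resonances cannot all be dropped. For $T^*\mathbb P^{n-1}$ a Bethe root goes to $0$ or $\infty$ exactly when $z=(-\hbar^{1/2})^{\pm n}$. For a general quiver some of the divisors in Definition \ref{def:par} may be removable, and we have not determined which.

\end{document}
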